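\documentclass{article}
\usepackage{amsmath, amssymb, amsthm, hyperref}
\usepackage[body={152mm, 215mm}, a4paper]{geometry}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\divi}{div}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
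\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Unbounded $p$-torsion in Tate-Shafarevich groups\\ in polylogarithmic dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every odd prime $p$ we find a dimension $g=O\bigl((\log p)^{12}\bigr)$ such that, over any number field, the $p$-torsion of the Tate-Shafarevich group is unbounded among geometrically simple principally polarised abelian varieties of dimension $g$. Earlier unboundedness results for general $p$ need dimension at least $p-1$. The proof compares a descent via a $p$-isogeny with a $2$-descent, on quadratic twists of varieties built from lattice polygons. The same comparison gives unbounded $p$-torsion for elliptic curves over number fields of degree at most $(p+13)/12$.
\end{abstract}

\section{Introduction}

The first unboundedness theorem for Tate-Shafarevich groups is due to Cassels~\cite{cassels}, who showed that $\Sha(E/\QQ)[3]$ is arbitrarily large as $E$ runs through the elliptic curves over $\QQ$. The same holds for $p=2$ by B\"olling~\cite{bolling} and Kramer~\cite{kramer}, for $p=5$ and $7$ by Fisher~\cite{fisher}, and for $p=13$ by Matsuno~\cite{mat07}. These are the primes for which $X_0(p)$ has genus zero. It is not known whether infinitely many primes occur as orders of elements in the groups $\Sha(E/\QQ)$; see~\cite{bc} for a recent account.

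Isogenies enter through the exact sequence
\begin{equation}\label{descent_eq}
0\longrightarrow B(K)/\varphi(A(K))\longrightarrow \Sel^{\varphi}(A/K)\longrightarrow \Sha(A/K)[\varphi]\longrightarrow 0
\end{equation}
attached to an isogeny $\varphi\colon A\to B$ over a number field $K$. For elliptic curves and $A[\varphi]\simeq\mu_p$, Gillibert and Wuthrich~\cite{gw} describe the middle term by units and logarithmic ideal classes, and they ask how much of $\Sha$ is explained in this way. In their description, each ``forward'' split multiplicative place removes a local condition. To make $\Sha$ large by this mechanism, one needs a supply of isogenies with many forward places, together with control of the Mordell-Weil rank.

For general $p$ one has to enlarge the field or the dimension, and the question is by how much. Kloosterman and Schaefer~\cite{ks} found unbounded $p$-Selmer groups of elliptic curves over fields of degree at most one more than the genus of $X_0(p)$. For $\Sha[p]$ itself, Kloosterman~\cite{kloo} used fields of degree $O(p^4)$, and this was lowered to $p$ by Clark and Sharif~\cite{cs} and by Matsuno~\cite{mat09}. Weil restriction then gives examples of dimension $p$ over $\QQ$. Shnidman and Weiss~\cite{sw} found elements of order $p$ for geometrically simple abelian varieties over $\QQ$. Flynn and Shnidman~\cite{fs} proved that $\Sha[p]$ is unbounded for such varieties in dimension $p-1$, when $p\geq 7$. Their varieties are isogenous to Jacobians of curves with an automorphism of order $p$, which forces the dimension to be at least linear in $p$.

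We show that a power of $\log p$ is enough. Our main result is Theorem~\ref{main_thm}:
\begin{quote}\itshape
There is an absolute constant $c$ such that, for every odd prime $p$, there is an integer $g\leq c\,(\log p)^{12}$ with the following property. Over every number field $K$, the dimension of $\Sha(A/K)[p]$ is unbounded as $A$ runs through the principally polarised abelian varieties of dimension $g$ with $\End(A_{\bar K})=\ZZ$.
\end{quote}
The dimension depends neither on $K$ nor on the size required of $\Sha[p]$. It follows that, for abelian varieties of a given dimension $g$, the analogue of Cassels' theorem holds at all odd primes up to $\exp(c'g^{1/12})$, for an absolute constant $c'>0$.

In Theorem~\ref{elliptic_thm} we return to elliptic curves and prove the statement of Kloosterman and Schaefer with $\Sha[p]$ in place of the Selmer group. For instance, $\Sha[11]$ and $\Sha[71]$ are unbounded for elliptic curves over quadratic fields. We do not obtain a dimension independent of $p$, and the question about elliptic curves over $\QQ$ remains open.

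The proof has two parts. The first, Theorem~\ref{criterion_thm}, converts forward places into elements of $\Sha$, with a loss that depends only on the dimension and on $[K:\QQ]$. A quadratic twist neutralises all other bad places, and a further twist bounds the rank. The idea of bounding the rank by a $2$-descent on a twist while keeping the $\varphi$-Selmer group large is Matsuno's~\cite{mat07}; see also~\cite{bkls,sw} for the use of local Selmer ratios. Our way of lowering the $2$-Selmer group follows Mazur and Rubin~\cite{mr}.

The second part provides the isogenies. To a symmetric lattice polygon $\Delta$ we attach a linear family of curves of genus at most the area of $\Delta$. Their Jacobians carry a rational torsion point governed by the \emph{numerator} of the area of the polar polygon (Proposition~\ref{torsion_prop}). That area is a sum of many fractions with small denominators, and we can make it divisible by $p^2$ while $\Delta$ stays very small (Proposition~\ref{polygon_prop}). Making it odd as well forces the $2$-torsion to be irreducible (Proposition~\ref{monodromy_prop}), as the first part requires. Producing torsion from functions with prescribed divisors is the method of Flynn~\cite{flynn} and Lepr\'evost~\cite{lep}, whose orders are at most quadratic in the genus. Equations of the shape we use, with linear forms in place of binomials, occur in the work of Liu and de Jeu~\cite{ldj} on $K_2$. Representing residues by short sums of reciprocals is a problem of Erd\H{o}s and Graham, see~\cite{croot}; we prove the variant that we need.

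The paper is arranged as follows. Section~\ref{descent_sec} contains the two descents. Section~\ref{polygon_sec}, which is elementary, constructs the polygons, and section~\ref{curves_sec} studies the associated curves. The main theorems are proved in section~\ref{sha_sec}, and section~\ref{example_sec} works out a small example.

\subsection{Hypotheses}

Throughout, $p$ is an odd prime and $K$ is a number field. No conjecture is assumed. In particular we never need the finiteness of $\Sha$.

\subsection{Notations}

The absolute Galois group of a field $F$ is $G_F$, and $F^\times/p$ stands for $F^\times$ modulo $p$-th powers. The completion of $K$ at a place $v$ is $K_v$. A quadratic character may be trivial. The twist of $\varphi\colon A\to B$ by a quadratic character $\chi$ is $\varphi^\chi\colon A^\chi\to B^\chi$. A rational number whose denominator is prime to $n$ is identified with its class in $\ZZ/n\ZZ$ when we write congruences modulo $n$. All constants implied by $\ll$ and $O(\cdot)$ are absolute.

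We use Hilbert's irreducibility theorem in the following form~\cite[Theorem 3.5.3]{topics}: for a finite set $S$ of places, the complement of a thin subset of $K^N$ is dense in $\prod_{v\in S}K_v^N$.

\section{Descent on quadratic twists}\label{descent_sec}

\subsection{Local information}

Let $\varphi\colon A\to B$ be an isogeny of degree $p$ between abelian varieties over $K$. At each place $v$ we have the injective Kummer map
$$
\kappa_v\colon B(K_v)/\varphi(A(K_v))\longrightarrow H^1(K_v,A[\varphi]),
$$
whose image is the kernel of the map to $H^1(K_v,A)$. Put
$$
\tau_v(\varphi)=\frac{\#\,B(K_v)/\varphi(A(K_v))}{\#\,A(K_v)[\varphi]}.
$$
We always have $\tau_v(\varphi)\geq 1/p$, and $\tau_v(\varphi)\geq 1$ if $A(K_v)[\varphi]=0$. At a finite place $v\nmid p$ of good reduction, the image of $\kappa_v$ is the unramified subgroup and $\tau_v(\varphi)=1$.

Extending the terminology of~\cite{gw}, we call a finite place $v\nmid p$ \emph{forward} for $\varphi$ if $A[\varphi]\simeq\mu_p$ over $K_v$ and $\kappa_v$ is surjective. At such a place
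$$
\tau_v(\varphi)=\#(K_v^\times/p)\big/\#\mu_p(K_v)=p .
$$

\subsection{Bounding the rank}

\begin{lem}\label{rank_lem}
Let $A/K$ be a principally polarised abelian variety of dimension $g\geq1$ such that $A[2]$ is a simple $G_K$-module. Let a quadratic character $\chi_v$ of $G_{K_v}$ be given at each place of a finite set $\Sigma$. Then there is a quadratic character $\chi$ of $G_K$ with these local components such that $\dim_{\FF_2}\Sel^2(A^\chi/K)<12g^3$.
\end{lem}

\begin{proof}
Characters with the given components exist by weak approximation. Choose one for which the $2$-Selmer group is smallest, and replace $A$ by that twist. Enlarge $\Sigma$ so that it contains the infinite places, the places above $2$ and the bad places of $A$. Assuming that $\dim\Sel^2(A/K)\geq 12g^3$, we will find a twist that is trivial at $\Sigma$ and has a smaller Selmer group.

Write $V=A[2]$, $F=K(V)$ and $G=\Gal(F/K)$. The group $G$ has order at most $2^{4g^2}$, so it is generated by $4g^2$ elements and $\dim H^1(G,V)\leq 8g^3$. By inflation-restriction, the image of $\Sel^2(A/K)$ in $\Hom_G(G_F^{\rm ab},V)$ has dimension at least $4g^2$. The field $\mathbb{K}=\End_G(V)$ has degree at most $2g$ over $\FF_2$. Hence there are Selmer classes $c_1,\dots,c_{2g}$ whose restrictions to $G_F$ are linearly independent over $\mathbb{K}$. As $V$ is simple, every proper submodule of $V^{2g}$ satisfies a non-trivial $\mathbb{K}$-linear relation. So $\mathbf{c}=(c_i)\colon G_F\to V^{2g}$ is surjective.

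Let $\mathfrak{m}$ be the product of $8$, of the finite places in $\Sigma$ and of the real places, and let $F'$ be the ray class field of $K$ modulo $\mathfrak{m}$. The commutator of $\sigma\in G_K$ and $\gamma\in G_F$ lies in $G_{FF'}$, and its image under $\mathbf{c}$ is $(\sigma-1)\mathbf{c}(\gamma)$. These elements generate $V^{2g}$, because $V$ is simple and non-trivial. So $\mathbf{c}(G_{FF'})=V^{2g}$.

By Chebotarev's theorem there is therefore a prime $\mathfrak{q}\notin\Sigma$, totally split in $FF'$, such that the values of the $c_i$ on a Frobenius element at $\mathfrak{q}$ form a basis of $V$. Thus the localisation map
\begin{equation}\label{loc_eq}
\Sel^2(A/K)\longrightarrow H^1_{\rm ur}(K_{\mathfrak{q}},V)\simeq V
\end{equation}
is surjective. Moreover $\mathfrak{q}$ has a generator $\varpi$ which is a square at every place of $\Sigma$.

Let $A'$ be the twist of $A$ by $K(\sqrt\varpi)$, and identify $A'[2]$ with $V$. The local conditions for $A$ and $A'$ agree at $\Sigma$. They also agree outside $\Sigma\cup\{\mathfrak{q}\}$, where both are the unramified condition. At $\mathfrak{q}$, some element $\sigma$ of the inertia group acts as $-1$ on $A'[2^\infty]$. So the $2$-primary torsion of $A'(K_{\mathfrak{q}})$ is $V$, and it maps onto $A'(K_{\mathfrak{q}})/2$ as $\mathfrak{q}$ is odd. The Kummer cocycle of a point $T\in V$ takes the value $T$ at $\sigma$. Hence the local condition for $A'$ meets $H^1_{\rm ur}(K_{\mathfrak{q}},V)$ trivially.

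Now let $c'\in\Sel^2(A'/K)$ and $c\in\Sel^2(A/K)$. Their local Tate pairings vanish away from $\mathfrak{q}$, hence also at $\mathfrak{q}$ by reciprocity. Since~\eqref{loc_eq} is surjective and the unramified subgroup is its own orthogonal complement, $c'$ is unramified at $\mathfrak{q}$. It is then trivial at $\mathfrak{q}$. So $\Sel^2(A'/K)$ lies in the kernel of~\eqref{loc_eq}, which contradicts minimality.
\end{proof}

\subsection{Global duality}

\begin{thm}\label{criterion_thm}
Let $A/K$ be a principally polarised abelian variety of dimension $g\geq 1$ such that $A[2]$ is a simple $G_K$-module. Let $\varphi\colon A\to B$ be an isogeny of degree $p$ and let $S$ be a finite set of forward places for $\varphi$. Then there is a quadratic twist $A^\chi$ of rank less than $12g^3$ such that
$$
\dim_{\FF_p}\Sha(A^\chi/K)[p]\geq \#S-[K:\QQ]-14g^3 .
$$
\end{thm}

\begin{proof}
At $v\in S$, let $\chi_v$ be trivial. At every other finite place which is bad for $A$ or lies above $p$, choose $\chi_v$ different from the character by which $G_{K_v}$ acts on $A[\varphi]$. Let $\chi$ be given by Lemma~\ref{rank_lem}. Then $A^\chi$ and $B^\chi$ have rank at most $12g^3-1$.

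We have $\tau_v(\varphi^\chi)=p$ for $v\in S$. At the other places where we prescribed $\chi_v$, the kernel of $\varphi^\chi$ has no non-zero $K_v$-point. The same holds at any remaining finite place where $\chi$ ramifies, since $A[\varphi]$ is unramified there. All further finite places are good for $A^\chi$ and prime to $p$. So $\tau_v(\varphi^\chi)\geq1$ for every finite $v\notin S$.

The formula of Greenberg and Wiles~\cite[Theorem 8.7.9]{nsw} states that an isogeny $\phi$ with kernel $M$ and dual isogeny $\hat\phi$ satisfies
$$
\frac{\#\Sel^{\phi}}{\#\Sel^{\hat\phi}}=\frac{\#M(K)}{\#\Hom_{G_K}(M,\bar K^\times)}\,\prod_v\tau_v(\phi).
$$
There are at most $[K:\QQ]$ infinite places, so $\dim\Sel^{\varphi^\chi}(A^\chi/K)\geq\#S-[K:\QQ]-1$. The first term of~\eqref{descent_eq} for $\varphi^\chi$ is a quotient of $B^\chi(K)/p$, whose dimension is at most $12g^3-1+2g$. The inequality follows.
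\end{proof}

\section{Polygons}\label{polygon_sec}

\subsection{Admissible polygons}

We consider convex polygons $\Delta$ with vertices in $\ZZ^2$ which are symmetric in both coordinate axes and have horizontal and vertical edges. Number the vertices $P_0,P_1,\dots,P_{4k}=P_0$ anticlockwise, so that $[P_0,P_1]$ is the bottom edge. Then $[P_k,P_{k+1}]$ is the right-hand vertical edge, and $P_{i+2k}=-P_i$. Write
$$
P_i-P_{i-1}=\ell_i\,e_i,\qquad N_i=\det(P_{i-1},e_i)=\det(P_i,e_i),\qquad z_i=\frac{e_i}{N_i}=\frac{P_i-P_{i-1}}{\det(P_{i-1},P_i)},
$$
where $e_i\in\ZZ^2$ is primitive and $\ell_i$, $N_i$ are positive integers. Since $\det(P_i,z_i)=\det(P_i,z_{i+1})=1$, the vector $z_i-z_{i+1}$ is a multiple of $P_i$. Taking the determinant with $z_{i+1}$ gives
\begin{equation}\label{z_eq}
z_i-z_{i+1}=\det(z_i,z_{i+1})\,P_i .
\end{equation}
The invariant that matters for us is
$$
R(\Delta)=\sum_{i=1}^{k}\det(z_i,z_{i+1})=\sum_{i=k+1}^{2k}\det(z_i,z_{i+1}),
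$$
where the two sums agree by symmetry. It is half the area of the polar polygon. We say that $\Delta$ is \emph{admissible} for $p$ if the following hold.
\begin{itemize}
\item[(A1)] $\ell_1\geq4$ and $\ell_{k+1}\geq 4$.
\item[(A2)] Every $N_i$ is odd, and $R(\Delta)\equiv1\pmod 2$.
\item[(A3)] Every $N_i$ is prime to $p$, and $R(\Delta)\equiv 0\pmod{p^2}$.
\end{itemize}

\begin{lem}\label{parity_lem}
If all vertices have odd coordinates and $e_i\equiv(1,0)\pmod 2$ for $1\leq i\leq k$, then {\rm (A2)} holds.
\end{lem}

\begin{proof}
By symmetry every $e_i$ is congruent to $(1,0)$ or to $(0,1)$, so every $N_i$ is odd. Among the integers $\det(e_i,e_{i+1})$ with $1\leq i\leq k$, exactly one is odd, namely the last.
\end{proof}

\subsection{Sums of reciprocals}

\begin{lem}\label{sums_lem}
Let $p$ be sufficiently large and $n=p^2$. There are an integer $m\ll\log p\,\log\log p$ and a set $\cB$ of odd positive integers, prime to $p$ and of size $O((\log p)^2)$, with the following property. For any units $\lambda_1,\dots,\lambda_m$ of $\ZZ/n\ZZ$ there are $b_1,\dots,b_m\in\cB$ such that every element of $\ZZ/n\ZZ$ equals $\sum_{j\in I}\lambda_j/b_j$ for some $I\subseteq\{1,\dots,m\}$.
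\end{lem}

\begin{proof}
Let $y=4\log n$ and let $s$ be the least integer with $3^s\geq y$. Let $\cB$ be the set of numbers $3^iq$ with $0\leq i\leq s$ and $q$ a prime in $(y,2y]$. They are less than $6y^2$, hence less than $p$. By the prime number theorem there are at least $2\log n/\log y$ such primes $q$. For $\theta\in\ZZ/n\ZZ$, denote by $\langle\theta\rangle$ its representative in $(-n/2,n/2)$.

Fix $\theta\neq0$. Call $q$ bad if the integers $r_i=\langle\theta/(3^iq)\rangle$ satisfy $|r_i|<n/6$ for all $0\leq i\leq s$. In that case $r_{i-1}=3r_i$ for $1\leq i\leq s$, so $|r_s|<n/(6y)$ and $|qr_s|<n/3$. Hence $qr_s=\langle\theta/3^s\rangle$. All bad primes therefore divide one non-zero integer of absolute value less than $n$, and there are at most $\log n/\log y$ of them. It follows that a proportion at least $1/(2s+2)$ of the elements $b\in\cB$ have $|\langle\theta/b\rangle|\geq n/6$. As $1-\cos(\pi/6)>1/8$, we get
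$$
\frac1{\#\cB}\sum_{b\in\cB}\Bigl|\cos\frac{\pi\langle\theta/b\rangle}{n}\Bigr|\leq 1-\frac1{16(s+1)} .
$$
Let $m$ be the least integer greater than $16(s+1)\log n$. Averaging over $\cB^m$, we find $b_1,\dots,b_m$ with
$$
\sum_{\theta\neq0}\ \prod_{j=1}^m\Bigl|\cos\frac{\pi\langle\theta\lambda_j/b_j\rangle}{n}\Bigr|\leq n\exp\Bigl(-\frac m{16(s+1)}\Bigr)<1 .
$$
Put $\zeta=\exp(2\pi\sqrt{-1}/n)$. The number of subsets $I$ with $\sum_{j\in I}\lambda_j/b_j=t$ is
$$
\frac{2^m}{n}\sum_{\theta\in\ZZ/n\ZZ}\zeta^{-\theta t}\prod_{j=1}^m\frac{1+\zeta^{\theta\lambda_j/b_j}}2 .
$$
The term $\theta=0$ of the sum is $1$, and the absolute values of the other terms add up to less than $1$. So this number is not zero.
\end{proof}

\subsection{The construction}

\begin{prop}\label{polygon_prop}
For every odd prime $p$ there is an admissible polygon of area $O\bigl((\log p)^{12}\bigr)$.
\end{prop}

\begin{proof}
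We first give some admissible polygon for each $p$. Take the octagon with $k=2$ and
\begin{equation}\label{octagon_eq}
P_1=(p^2,\,4-3p^2),\qquad P_2=(p^2+2,\,8-3p^2).
\end{equation}
Here $e_2=(1,2)$, $N_1=3p^2-4$, $N_2=5p^2-4$ and $N_3=p^2+2$. So
$$
R=\frac{2N_3+N_1}{N_1N_2N_3}=\frac{5p^2}{N_1N_2N_3},
$$
and the octagon is admissible by Lemma~\ref{parity_lem}. We may now assume that $p$ is sufficiently large.

\emph{A family of polygons.} Take $m$ and $\cB$ from Lemma~\ref{sums_lem}. For $1\leq j\leq m$ let $t_j=2j+1$, and put
$$
H=2t_m^2,\qquad M=16H+2,\qquad L=2M\max\cB+1,
$$
$$
w_j=(t_j,\,t_j^2-H),\qquad u_j=(1,\,2t_j),\qquad d_j=\det(w_j,u_j)=t_j^2+H .
$$
The points $w_j$ lie on a parabola, with tangent vectors $u_j$. The positive integers $M$, $L$, $L+4$ and $d_j$ are bounded by a power of $\log p$, so they are prime to $p$. Apply Lemma~\ref{sums_lem} to the units
$$
\lambda_j=\frac{32}{M\,d_j\,L\,(L+4)^2}
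$$
and put $a_j=Mb_j$. Then $a_j\equiv2\pmod 4$ and $16H<a_j<L/2$. Define
$$
B_j^-=Lw_j-a_ju_j,\qquad B_j=(L+4)w_j,\qquad B_j^+=Lw_j+a_ju_j .
$$
For $I\subseteq\{1,\dots,m\}$, consider the broken line through $B_1^-,B_1^+,B_2^-,B_2^+,\dots,B_m^+$, with $B_j$ inserted between $B_j^-$ and $B_j^+$ for each $j\in I$. The edge vectors that can occur are
$$
2a_ju_j,\qquad a_ju_j\pm4w_j,\qquad L\,(2,\,4t_j+4)-a_ju_j-a_{j+1}u_{j+1}.
$$
Their first coordinates are positive, and their slopes are respectively
$$
2t_j,\qquad 2t_j\mp\frac{4d_j}{a_j\pm4t_j},\qquad 2t_j+2+\frac{2(a_j-a_{j+1})}{2L-a_j-a_{j+1}} .
$$
The fractions here have absolute value less than $1$, and $2t_{j+1}=2t_j+4$. So the slopes are positive and strictly increasing along the line. The first coordinate of $B_1^-$ is greater than $2$ and the second coordinate of $B_m^+$ is less than $-2$. Hence the broken line is the part $P_1,\dots,P_k$ of the boundary of a symmetric convex polygon $\Delta_I$ satisfying (A1).

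All vertices of $\Delta_I$ have odd coordinates. We have $u_j\equiv(1,0)\pmod 2$, and the edge vectors of the second and third kind are congruent to $(2,0)$ modulo $4$. So (A2) holds by Lemma~\ref{parity_lem}. The polygon has width $O(Lm)$ and height $O(Lm^2)$, and $L\ll m^2(\log p)^2$. Its area is therefore
$$
\ll m^7(\log p)^4\ll(\log p)^{11}(\log\log p)^7\ll(\log p)^{12}.
$$
Each $N_i$ is at most twice the area, hence is prime to $p$.

\emph{Choice of $I$.} Let us see how $R$ changes when $B_j$ is inserted. We drop the index $j$. The vector $z=u/(Ld)$ attached to the edge $[B^-,B^+]$ is replaced by the two vectors
$$
z^-=\frac{au+4w}{a\,d\,(L+4)},\qquad z^+=\frac{au-4w}{a\,d\,(L+4)} .
$$
If $z'$ is attached to the preceding edge, then $z'$, $z^-$ and $z$ lie on the affine line $\det(B^-,\cdot)=1$. So $\det(z',z)=\det(z',z^-)+\det(z^-,z)$. The same remark applies at $B^+$. The change in $R$ is thus
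$$
\det(z^-,z^+)-\det(z^-,z)-\det(z,z^+)=\frac{8}{a\,d\,(L+4)^2}-\frac{8}{a\,d\,L\,(L+4)}=-\frac{32}{a\,d\,L\,(L+4)^2}.
$$
In other words $R(\Delta_I)=R(\Delta_\emptyset)-\sum_{j\in I}\lambda_j/b_j$. By the choice of the $b_j$, this is divisible by $p^2$ for some $I$.
\end{proof}

\section{The curves attached to a polygon}\label{curves_sec}

In this section $\Delta$ is admissible for $p$, and $g\geq1$ is its number of interior lattice points. By Pick's formula, $g$ is at most the area of $\Delta$.

\subsection{The family and its cusps}

Let $x$, $y$ be the coordinates on $\mathbb{G}_m^2$, and write $X^\omega=x^{\omega_1}y^{\omega_2}$ for $\omega\in\ZZ^2$. Call an index $i$ \emph{slanted} if $1\leq i\leq 2k$ and $i\neq1,k+1$. Put
$$
f_i=\prod_{c=1}^{\ell_i}(X^{e_i}-c)\quad(1\leq i\leq 2k),\qquad\qquad \Lambda=X^{P_0}\prod_{i\text{ slanted}}f_i ,
$$
and let $U\subseteq\mathbb{G}_m^2$ be the open set where $\Lambda\neq0$. Let $\cQ$ be the affine space over $\QQ$ of polynomials $Q(x,y)$ of degree at most $\ell_1-2$ in $x$ and at most $\ell_{k+1}-2$ in $y$. We study the curves
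\begin{equation}\label{curve_eq}
\Pi_Q=1,\qquad\text{where}\qquad \Pi_Q=\Lambda\cdot\bigl(f_1f_{k+1}+xy\,Q\bigr).
\end{equation}
The solutions in $\mathbb{G}_m^2$ lie in $U$, where the equation can be written as
\begin{equation}\label{rho_eq}
Q=\rho,\qquad\text{with}\qquad\rho=\frac{\Lambda^{-1}-f_1f_{k+1}}{xy}\in\mathcal{O}(U).
\end{equation}

The Newton polygon of $\Pi_Q$ is $P_0+\sum_{i=1}^{2k}[0,\ell_ie_i]=\Delta$, and the origin is in its interior. The monomials of $xyQ$ are interior to the Newton rectangle of $f_1f_{k+1}$. So the part of $\Pi_Q-1$ supported on the edge numbered $i$ or $i+2k$ is a non-zero monomial times $f_i$, and it does not depend on $Q$.

Let $Y$ be a smooth projective toric surface whose fan refines the normal fan of $\Delta$. The $i$-th edge corresponds to a boundary divisor $D_i$ with
$$
\ord_{D_i}(X^\omega)=\det(e_i,\omega),\qquad\qquad\ord_{D_i}(\Pi_Q)=-N_i .
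$$
Let $C_Q$ be the closure of~\eqref{curve_eq} in $Y$. It belongs to the linear system defined by $\Delta$, so it is connected of arithmetic genus $g$, see~\cite[\S10.5]{cls}. As the $f_i$ have simple roots, $C_Q$ meets the boundary of $Y$ transversally, at smooth points that do not depend on $Q$. These are the points $(i,c)\in D_i$ and $(i+2k,c)\in D_{i+2k}$ where $X^{e_i}=c$, for $1\leq i\leq 2k$ and $1\leq c\leq\ell_i$. We call them the \emph{cusps}; they are rational over $\QQ$.

The curves $C_Q$ form a proper flat family $\pi\colon\cC\to\cQ$, and the cusps are sections along which $\pi$ is smooth. Solving~\eqref{rho_eq} for the constant term of $Q$, we see that the complement of these sections is the product of $U$ with an affine space. So $\cC$ is smooth and geometrically irreducible.

The curve $C_Q$ is singular at a point of $U$ exactly when $Q$ and $\rho$ have the same $1$-jet there. These are three independent affine conditions on $Q$. Hence the closed set $\cD\subset\cQ$ parametrising singular curves is geometrically irreducible, of codimension at least one. Put $\cQ^0=\cQ\setminus\cD$. For $Q\in\cQ^0$, the Jacobian of $C_Q$ is denoted by $J_Q$.

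\subsection{Units and torsion}

Up to constants, the units on $U$ over any field of characteristic zero are the functions
\begin{equation}\label{unit_eq}
u=X^\omega\prod_{i\text{ slanted}}\ \prod_{c=1}^{\ell_i}(X^{e_i}-c)^{\alpha_{i,c}} .
\end{equation}
We set $\alpha_{1,c}=\alpha_{k+1,c}=0$.

\begin{lem}\label{order_lem}
Let $1\leq i\leq 2k$. The order of $u$ on $C_Q$ at the cusp $(i,c)$ is $\ord_{D_i}(u)+\alpha_{i,c}N_i$.

Suppose that $\alpha_{j,c}=\alpha_j$ is independent of $c$ for all $j$, and put $W_i=\omega+\sum_{j=1}^i\alpha_j\ell_je_j$. Then the orders of $u$ at $(i,c)$ and at $(i+2k,c)$ are respectively
$$
\det(e_i,\,W_i-\alpha_iP_i)\qquad\text{and}\qquad\det(e_i,\,W_i-\alpha_iP_i-W_0-W_{2k}).
$$
\end{lem}

\begin{proof}
Let $D$ be $D_i$ or $D_{i+2k}$. The function $u\,\Pi_Q^{-\alpha_{i,c}}$ agrees with $u$ on $C_Q$. Near the cusp of $D$ where $X^{e_i}=c$, its divisor on $Y$ is a multiple of $D$, with multiplicity $\ord_D(u)+\alpha_{i,c}N_i$. By transversality this is the order of $u$ at the cusp.

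We have $\ord_{D_i}(f_j)=\min\bigl(0,\ell_j\det(e_i,e_j)\bigr)$, and likewise for $D_{i+2k}$ with $-e_i$ in place of $e_i$. For $1\leq j\leq 2k$ the sign of $\det(e_i,e_j)$ is that of $j-i$. Under the second assumption this gives
$$
\ord_{D_i}(u)=\det(e_i,W_i),\qquad\ord_{D_{i+2k}}(u)=-\det(e_i,\,W_0+W_{2k}-W_i).
$$
We conclude with $N_i=-\det(e_i,P_i)$.
\end{proof}

\begin{prop}\label{torsion_prop}
There is a function $f=X^\omega\prod_{i\text{ \rm slanted}}f_i^{\alpha_i}$, with some $\alpha_i$ prime to $p$, whose divisor on every smooth $C_Q$ is divisible by $p^2$.
\end{prop}

\begin{proof}
We compute modulo $p^2$, which is possible by (A3). Put $\omega=z_1$ and
$$
\alpha_i=\sum_{j=1}^{i-1}\det(z_j,z_{j+1})\qquad(1\leq i\leq 2k+1).
$$
Then $\alpha_1=0$, $\alpha_{k+1}=R(\Delta)=0$ and $\alpha_{2k+1}=2R(\Delta)=0$. We have $W_0=\alpha_1P_0+z_1$ and $W_i-W_{i-1}=\alpha_i(P_i-P_{i-1})$. By induction and~\eqref{z_eq},
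$$
W_i=\alpha_iP_i+z_i=\alpha_{i+1}P_i+z_{i+1}\qquad(1\leq i\leq 2k).
$$
So $\det(e_i,W_i-\alpha_iP_i)=0$ and $W_{2k}=z_{2k+1}=-W_0$. Lift $\omega$ and the $\alpha_i$ with slanted index to integers. By Lemma~\ref{order_lem}, the resulting function has order divisible by $p^2$ at every cusp, and it has no other zero or pole on $C_Q$.

If all $\alpha_i$ were divisible by $p$, then~\eqref{z_eq} would give $z_1\equiv z_{k+1}\pmod p$. This is impossible, as $z_1=(1/N_1,0)$ and $z_{k+1}=(0,1/N_{k+1})$.
\end{proof}

Modulo $2$, the same recursion has no non-trivial solution.

\begin{lem}\label{two_lem}
We have $H^1(\cC(\CC),\FF_2)=0$.
\end{lem}

\begin{proof}
Restriction to the complement of the cusps embeds this group into $H^1(U(\CC),\FF_2)$. Since $\Pic(U_\CC)=0$, the latter is the group of units on $U_\CC$ modulo squares. So we must show that a unit~\eqref{unit_eq} with even order at every cusp is a square.

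We compute modulo $2$. As $N_i$ is odd, the first part of Lemma~\ref{order_lem} gives $\alpha_{i,c}=\ord_{D_i}(u)$. After changing $u$ by a square, we may thus assume that $\alpha_{i,c}=\alpha_i$ is independent of $c$. The second part then gives $W_i-\alpha_iP_i=\beta_iz_i$ for some $\beta_i\in\FF_2$. This vector is also $W_{i-1}-\alpha_iP_{i-1}$. For $1\leq i<2k$ we obtain
$$
\alpha_iP_i+\beta_iz_i=W_i=\alpha_{i+1}P_i+\beta_{i+1}z_{i+1}.
$$
Applying $\det(P_i,\cdot)$ shows that all $\beta_i$ have the same value $\beta$. As $P_i\neq0$, equation~\eqref{z_eq} now gives $\alpha_{i+1}-\alpha_i=\beta\det(z_i,z_{i+1})$. Hence $0=\alpha_{k+1}-\alpha_1=\beta R(\Delta)$, and $\beta=0$ by (A2). So all $\alpha_i$ vanish, and so does $\omega=W_0$.
\end{proof}

\subsection{Monodromy}

Fix a smooth complex fibre $C$, and let $\Gamma$ be the image of $\pi_1(\cQ^0(\CC))$ in the automorphism group of $H_1(C,\ZZ)$.

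\begin{prop}\label{monodromy_prop}
The group $\Gamma$ acts irreducibly on $H_1(C,\FF_2)$. Every subgroup of finite index in $\Gamma$ acts absolutely irreducibly on $H_1(C,\QQ)$.
\end{prop}

\begin{proof}
We work over $\CC$. Embed $U$ in a projective space by $\rho$ and the monomials allowed in $Q$. By~\eqref{rho_eq}, $\cQ$ is an affine chart of the dual space, and $\cD$ is the part of the dual variety in this chart. If $\cD$ is a hypersurface, the curve above a general point of $\cD$ has a single singular point, an ordinary node~\cite[Chapter 1, Theorem 1.5]{gkz}. So in any case there is an open set $\cQ'\supseteq\cQ^0$, with complement of codimension at least two, such that $\cD\cap\cQ'$ is a smooth, possibly empty, hypersurface parametrising curves with one node. As $\cC$ is smooth, the local monodromy around it is the transvection $T_\delta\colon\xi\mapsto\xi\pm(\xi\cdot\delta)\,\delta$ in a vanishing cycle $\delta$.

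We claim that $\Gamma$ fixes no non-zero element of $H^1(C,\FF_2)\simeq H_1(C,\FF_2)$. A cohomology class fixed by $T_\delta$ vanishes on $\delta$, so it comes from a unique class on the nodal fibre. A class fixed by $\Gamma$ therefore defines a section of $R^1\pi_*\FF_2$ over $\cQ'$. Since $\pi$ has connected fibres and a section, the Leray spectral sequence shows that it comes from $H^1(\pi^{-1}(\cQ'),\FF_2)$. This group is $H^1(\cC,\FF_2)$, because we removed a closed set of codimension at least two from a smooth variety. The claim now follows from Lemma~\ref{two_lem}.

In particular $\Gamma$ is non-trivial, so $\cD$ is a hypersurface. As it is irreducible and $\cQ$ is an affine space, $\Gamma$ is generated by the $T_\delta$ with $\delta$ in a single orbit of $\Gamma$. Any class orthogonal to this orbit is fixed by $\Gamma$. By the claim, the orbit spans $H_1(C,\FF_2)$, and hence it spans $H_1(C,\QQ)$.

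Let $F$ be $\FF_2$ or a field of characteristic zero, and let $W\neq0$ be a $\Gamma$-stable subspace of $H_1(C,F)$. Some $\delta$ in the orbit is not orthogonal to $W$. Applying $T_\delta-1$, we see that $W$ contains $\delta$, hence the whole orbit. So $W=H_1(C,F)$. Finally, a subgroup of finite index contains a positive power $T_\delta^e$ of each $T_\delta$, and $T_\delta^e-1=e\,(T_\delta-1)$. In characteristic zero it therefore has the same stable subspaces as $\Gamma$.
\end{proof}

\begin{cor}\label{special_cor}
For all $Q\in\cQ^0(K)$ outside a thin set, $J_Q[2]$ is a simple $G_K$-module and $\End(J_{Q,\bar K})=\ZZ$.
\end{cor}

\begin{proof}
The \'etale fundamental group of $\cQ^0_K$ acts on the $2$-adic Tate module through a compact $2$-adic Lie group that contains $\Gamma$. By Serre's form of Hilbert's theorem for such groups~\cite[\S10.6]{serre}, the image of $G_K$ acting on $T_2J_Q$ is this whole group for $Q$ outside a thin set. By Proposition~\ref{monodromy_prop}, $J_Q[2]$ is then simple, and only scalars commute with an open subgroup of $G_K$ on $T_2J_Q\otimes\QQ_2$. The second property gives $\End(J_{Q,\bar K})=\ZZ$.
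\end{proof}

\subsection{The image of the local Kummer map}

Let $f$ be the function of Proposition~\ref{torsion_prop}.

\begin{lem}\label{local_lem}
Let $v\nmid p$ be a finite place of $K$. There is a non-empty open set $\Omega_v\subseteq\cQ^0(K_v)$ such that, for $Q\in\Omega_v$, the curve $C_Q$ has points $s_0,s_1,s_2\in U(K_v)$ for which $f(s_1)/f(s_0)$ and $f(s_2)/f(s_0)$ generate $K_v^\times/p$.
\end{lem}

\begin{proof}
The map $U(K_v)\to K_v^\times/p$ induced by $f$ is locally constant. It is also surjective. Indeed, take $i$ with $p\nmid\alpha_i$, and a rational point of the curve $X^{e_i}=1$ lying on no other component of $\Lambda=0$. Near this point, $f$ is a constant times $(X^{e_i}-1)^{\alpha_i}$ modulo $p$-th powers, and $X^{e_i}-1$ takes all small values.

Let $Z$ be the variety of quadruples $(Q,s_0,s_1,s_2)$ where the $s_j\in U\cap C_Q$ have distinct $x$-coordinates. By (A1), $Q$ may involve $1$, $x$ and $x^2$, so the three conditions $Q(s_j)=\rho(s_j)$ are independent. Hence $Z$ is a bundle of affine spaces over a dense open subset of $U^3$. In particular it is smooth and geometrically irreducible.

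The group $K_v^\times/p$ is generated by two elements. So the points of $Z(K_v)$ where the two ratios generate it form a non-empty open set, which is Zariski dense in $Z$. The preimage $Z^0$ of $\cQ^0$ in $Z$ is Zariski open, and it is non-empty because $x$ is not constant on a smooth $C_Q$. So our open set meets $Z^0(K_v)$. The morphism $Z^0\to\cQ^0$ is smooth, hence open on $K_v$-points, and we take for $\Omega_v$ the image of the intersection.
\end{proof}

\section{Large Tate-Shafarevich groups}\label{sha_sec}

\subsection{Abelian varieties}

\begin{thm}\label{main_thm}
There is an absolute constant $c$ such that, for every odd prime $p$, there is an integer $g\leq c\,(\log p)^{12}$ with the following property. For every number field $K$ and every $r\geq1$, there is a principally polarised abelian variety $A/K$ of dimension $g$ and rank less than $12g^3$ such that
$$
\End(A_{\bar K})=\ZZ\qquad\text{and}\qquad\dim_{\FF_p}\Sha(A/K)[p]\geq r .
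$$
\end{thm}

\begin{proof}
Take the polygon of Proposition~\ref{polygon_prop}, and let $g$ be the genus of the corresponding curves. It depends only on $p$. Let $S$ be a set of $r+[K:\QQ]+14g^3$ finite places of $K$ not above $p$. By Hilbert's theorem there is $Q\in\cQ^0(K)$ which satisfies the conclusion of Corollary~\ref{special_cor} and lies in $\Omega_v$ for all $v\in S$. Write $J=J_Q$, and let $P\in J(K)$ be the class of the divisor $p^{-2}\divi(f)$.

The point $P$ has order exactly $p^2$. Otherwise $f$ would be a constant times a $p$-th power in $K(C_Q)$, and the ratios in Lemma~\ref{local_lem} would be trivial in $K_v^\times/p$ for $v\in S$.

Let $\psi\colon J_1\to J$ be the dual of the isogeny $J\to J/\langle pP\rangle$. Its kernel is $\mu_p$. The divisor of $f$ is $p$ times a divisor representing $pP$. So the Kummer map $J(K_v)\to K_v^\times/p$ of $\psi$ is given by evaluating $f$ on divisors of degree zero away from the cusps, see~\cite{schaefer} or~\cite[\S3]{fs}. By Lemma~\ref{local_lem}, every $v\in S$ is forward for $\psi$. In other words
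\begin{equation}\label{zero_eq}
H^1(K_v,\ker\psi)\longrightarrow H^1(K_v,J_1)\quad\text{is zero for all }v\in S .
\end{equation}

Next we restore the principal polarisation. Lift $P$ to an element $\varepsilon$ of the Tate module $T=T_pJ$, so that $G_K$ fixes $\varepsilon$ modulo $p^2T$. As $\varepsilon\notin pT$, there is an orthogonal decomposition $T=(\ZZ_p\varepsilon\oplus\ZZ_p\varepsilon')\perp T'$ for the Weil pairing. The Tate module of $J_1$ is the set of elements of $T$ that pair trivially with $\varepsilon$ modulo $p$, that is,
$$
T_pJ_1=\ZZ_p\,\varepsilon\oplus\ZZ_p\,p\varepsilon'\oplus T' .
$$
Consider the lattice
$$
T^*=\ZZ_p\,p^{-1}\varepsilon\oplus\ZZ_p\,p\varepsilon'\oplus T' .
$$
It is stable under $G_K$, because $p^{-1}\varepsilon$ is fixed modulo $pT\subseteq T_pJ_1$. So it is the Tate module of the target of an isogeny $\iota\colon J_1\to A_0$ of degree $p$ over $K$. As $T^*$ is self-dual, the principal polarisation of $J$ induces one on $A_0$. As $T\cap T^*=T_pJ_1$, the map $\iota$ is injective on $\ker\psi\simeq T/T_pJ_1$.

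Let $\varphi\colon A_0\to A_0/\iota(\ker\psi)$ be the quotient map. Its kernel is $\mu_p$, and every $v\in S$ is forward for $\varphi$ by~\eqref{zero_eq}. The module $A_0[2]\simeq J[2]$ is simple. Theorem~\ref{criterion_thm} now gives a quadratic twist $A$ of $A_0$ with the required rank and Tate-Shafarevich group. It is principally polarised, and it is isogenous to $J$ over $\bar K$, so $\End(A_{\bar K})=\ZZ$.
\end{proof}

Since each group $\Sha(A/K)[p]$ is finite, there are infinitely many such varieties for every $r$. Multiplying by elliptic curves to adjust the dimension, we obtain the following.

\begin{cor}
There is an absolute constant $c'>0$ such that, for every number field $K$, every $g\geq1$ and every odd prime $p\leq\exp(c'g^{1/12})$, the group $\Sha(A/K)[p]$ is unbounded as $A$ runs through the principally polarised abelian varieties of dimension $g$ over $K$.
\end{cor}

\subsection{Elliptic curves}

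\begin{thm}\label{elliptic_thm}
Let $p$ be an odd prime and $F$ a number field. Suppose that there is a morphism $h\colon X_0(p)\to\PP^1$ of degree $d\geq1$ over $F$. Then for every $r\geq1$ there are an extension $K/F$ of degree $d$ and an elliptic curve $E/K$ with $\dim_{\FF_p}\Sha(E/K)[p]\geq r$.
\end{thm}

\begin{proof}
Let $S_0$ be a set of $r+d\,[F:\QQ]+14$ finite places of $F$ not above $p$. For $v\in S_0$, the Tate curves $E_q$ over $F_v$ with their subgroups $\mu_p$ fill a punctured neighbourhood of a cusp in $X_0(p)(F_v)$. The image of this neighbourhood under $h$ contains a non-empty open set $\Omega_v\subseteq F_v$.

Apply Hilbert's theorem to the composite $X_0(2p)\to X_0(p)\to\PP^1$, of degree $3d$. We get $t\in F$, lying in every $\Omega_v$, whose fibre is a single point of degree $3d$ with $j\neq0,1728,\infty$. Then $h^{-1}(t)$ is a point with residue field $K$ of degree $d$ over $F$. It comes from an isogeny $\varphi\colon E\to E'$ of degree $p$ over $K$, unique up to quadratic twist~\cite[VI.3.2]{dr}. The group $G_K$ permutes the points of order two of $E$ transitively, so $E[2]$ is simple.

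Above each $v\in S_0$ there is a place $v'$ of $K$ with $K_{v'}=F_v$ at which $(E,E[\varphi])$ is a quadratic twist of some $(E_q,\mu_p)$. After a global twist, we may assume that all these local twists are trivial. At $v'$, the Kummer map is then induced by the surjection $K_{v'}^\times/q^{p\ZZ}\to K_{v'}^\times/p$, as in~\cite[\S2.1]{gw}. So the places $v'$ are forward, and we conclude by Theorem~\ref{criterion_thm} with $g=1$.
\end{proof}

The curve $X_0(p)$ has a rational point and genus at most $(p+1)/12$. By Riemann-Roch, and by Ogg's list of hyperelliptic modular curves~\cite{ogg}, we deduce the following.

\begin{cor}
For every odd prime $p$, the group $\Sha(E/K)[p]$ is unbounded for elliptic curves over number fields of degree at most $(p+13)/12$. Quadratic fields suffice for
$$
p\in\{11,17,19,23,29,31,37,41,47,59,71\}.
$$
For $p\in\{3,5,7,13\}$ it is unbounded over each fixed number field.
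\end{cor}

\section{An example}\label{example_sec}

The following case of Proposition~\ref{torsion_prop} can be checked by hand. For $p=3$, the octagon~\eqref{octagon_eq} has
$$
P_0=(-9,-23),\quad P_1=(9,-23),\quad P_2=(11,-19),\quad P_3=(11,19),\quad P_4=(9,23).
$$
So $(N_1,N_2,N_3,N_4)=(23,41,11,41)$ and $R=45/(23\cdot41\cdot11)$. The slanted directions are $e_2=(1,2)$ and $e_4=(-1,2)$, with $\ell_2=\ell_4=2$. Modulo $9$, the recursion gives $\omega=(2,0)$, $\alpha_2=-1$ and $\alpha_4=1$. Thus
$$
f=\frac{(y^2-x)(y^2-2x)}{(xy^2-1)(xy^2-2)} .
$$
We find $W_0=W_1=(2,0)$, $W_2=W_3=(0,-4)$ and $W_4=(-2,0)$. By Lemma~\ref{order_lem}, the function $f$ has a pole of order $45$ at the four cusps on $D_2$ and $D_6$, a zero of order $45$ at the four cusps on $D_4$ and $D_8$, and no other zero or pole.

\end{document}
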